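# Quantum modularity of $q$-hypergeometric terms and state integrals in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** An, Garoufalidis and Li proved that the descendant state integral of the $(-2,3,7)$-pretzel knot, a one-dimensional integral, factorizes into $q$-series, satisfies a self-dual $q$-difference equation, and gives a cocycle that extends to the cut plane. We prove the extension theorem for every proper $q$-hypergeometric term in any number of variables, and for all of $\mathrm{SL}_2(\mathbb Z)$. In particular, Nahm sums of every rank are entries of vector-valued quantum modular forms. The extension is meromorphic in general. Under an explicit nondegeneracy condition it is holomorphic, and we also prove self-duality and factorization of the multi-dimensional state integrals.

## 1. Introduction

Write $e(w)=e^{2\pi \mathrm i w}$, $q=e(\tau)$, $\tilde q=e(-1/\tau)$ and $\mathbb C'=\mathbb C\setminus(-\infty,0]$. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with bottom row $(c,d)$, put $j_\gamma=c\tau+d$ and $\mathbb C_\gamma=\{\tau: j_\gamma\in\mathbb C'\}$. Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

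### 1.1. Previous results

A matrix-valued holomorphic quantum modular form has a cocycle $\Omega_\gamma(\tau)$ that continues analytically to $\mathbb C_\gamma$. The known cases include the following.

- Garoufalidis and Zagier introduced the notion for the knots $4_1$ and $5_2$ [GZ], using the factorization of one-dimensional state integrals in [GK].
- An, Garoufalidis and Li proved factorization, self-duality and continuation for the $(-2,3,7)$-pretzel knot [AGL].
- Garoufalidis and Wheeler treated the generalized $q$-hypergeometric equation and several further examples. They expect all proper $q$-hypergeometric modules to be modular [GW, §1.1].
- Wheeler treated a closed hyperbolic manifold and rank-one Nahm sums with even $A$ [Wh]. Park treated $\Sigma(2,3,7)$ [Pa].
- Garoufalidis, Radchenko and Wheeler constructed the full cocycle for the one-dimensional integrals $\int\Phi_b(x)^Be^{-A\pi \mathrm i x^2}dx$ [GRW].

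These results concern particular examples or one-dimensional families. In higher dimension factorization is expected [BDP, GK, AGL], but I know of no general theorem.

### 1.2. Data

For $\tau\notin\mathbb R$ put
$$\phi(w)=\prod_{k\ge0}(1-q^ke(w))\quad(|q|<1),\qquad \phi(w)=\prod_{k\ge1}(1-q^{-k}e(w))^{-1}\quad(|q|>1),$$
and $\theta(w)=\phi(w)\phi(\tau-w)$. In both cases
$$\phi(w)=(1-e(w))\phi(w+\tau),\qquad \theta(w+k\tau)=(-1)^ke(-kw)q^{-k(k-1)/2}\theta(w).\tag{1}$$

Fix integers $r,\nu\ge1$ and $m\ge0$. The variables are $z\in\mathbb C^r$, and the parameters are $p=(u,\tau)\in\mathbb C^m\times\mathbb C$. A *datum* $\mathcal D$ consists of signs $\epsilon_\alpha$ and two finite lists $\ell_i$, $\kappa_\alpha$ of functions of the shape
$$Q\cdot z+Q'\cdot u+c_1\tau+c_2,\qquad 0\ne Q\in\mathbb Z^r,\quad Q'\in\mathbb Z^m,\quad c_1,c_2\in\tfrac1\nu\mathbb Z .$$
Let $Q_i$ and $P_\alpha$ be the $z$-coefficients of $\ell_i$ and $\kappa_\alpha$. For $K\in\mathbb Z$ set
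$$\Theta=\prod_\alpha\theta(\kappa_\alpha)^{-\epsilon_\alpha},\qquad F_K=\Theta\prod_i\phi(\ell_i+K\tau),\qquad A=\sum_\alpha\epsilon_\alpha P_\alpha P_\alpha^\top .$$
Write $x_l=e(z_l)$, $t_l=e(u_l)$ and $(\sigma^nf)(z)=f(z+n\tau)$ for $n\in\mathbb Z^r$. By (1),
$$\sigma^n\Theta=\chi(n)\,q^{n^\top An/2}x^{An}\,\Theta\tag{2}$$
for a character $\chi$.

Every symmetric integer matrix $A$ occurs, and factors $\theta(z_l)/\theta(z_l+\cdots)$ adjust $\chi$. Since $1/\phi(w)=\phi(\tau-w)/\theta(w)$, Pochhammer symbols may occur with either exponent. Thus $\sigma^nF_0/F_0$ is the general proper $q$-hypergeometric term in $n$.

Let $R=\mathbb C[q^{\pm1/\nu},t^{\pm1}]$ and
$$\mathcal M=\bigcup_K R[x^{\pm1}]F_K,\qquad M=\mathcal M\Big/\sum_n(\sigma^n-1)\mathcal M .$$
So $M$ is the module of descendants modulo telescoping relations, that is, the top $q$-de Rham cohomology [Ao]. Write $\mathcal M_p$ and $M_p$ for the fibres at $p$.

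The group acts on parameters by $\gamma p=(u/j_\gamma,\gamma\tau)$, and on data by $(\gamma\ell)(z/j_\gamma,\gamma p)=\ell(z,p)/j_\gamma$. This changes only the constants $c_1,c_2$, and $\mathcal M$ depends on them only modulo $\mathbb Z$. So the orbit of $M$ is finite, and it is a single module when $\nu=1$.

*An object evaluated at $\gamma p$ always refers to the datum $\gamma\mathcal D$.* Taking the direct sum over the orbit removes the need for this convention.

Each module in the orbit has finite rank (§2.2). For each, fix a column vector $\mathbf f$ of elements forming a basis over $\operatorname{Frac}R$. Call $p$ *generic* if $\tau\notin\mathbb R$ and $\mathbf f$ is a basis of the fibre at every $\gamma p$. Generic points are dense.

### 1.3. Periods and sums

Let $\tau\notin\mathbb R$ and $\Lambda=\mathbb Z+\tau\mathbb Z$. On $\mathbb C^r\times\mathbb R^r\ni(z,s)$ put
$$v=\operatorname{Im}z/\operatorname{Im}\tau-s .$$
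We use complex differential forms modulo $dz_1,\dots,dz_r$, defined off the divisors $\ell_i\in\Lambda$ and $\kappa_\alpha\in\Lambda$. Let $\mathcal C_p$ be the complex of $\Lambda^r$-invariant forms $\eta$ with the following property:

> On each region where $v$ is bounded there are $K,C$ such that $\eta=F_Kh$, where $h$ is smooth and all derivatives of its coefficients are $O(e^{C|s|})$.

For $\rho\in C_c^\infty(\mathbb R^r)$ of integral $1$ and $f\in\mathcal M_p$, put
$$\eta_f=\sum_{n\in\mathbb Z^r}(\sigma^nf)\,\rho(v+n)\,dv_1\cdots dv_r,\qquad \Pi_pf=[\eta_f]\in H^r(\mathcal C_p).$$
Let $\iota_\gamma(z,s)=(z/j_\gamma,|j_\gamma|s)$.

Next we define the $q$-series attached to a datum. Let $g=\Theta$ if $|q|<1$, and $g=\Theta\prod\theta(\ell_i)$ if $|q|>1$. Then $f/g$ is entire for all $f\in\mathcal M_p$. Let $\mathfrak a$ be an ideal of finite codimension in the ring $\mathcal O_{z_0}$ of germs at a point $z_0$.

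Call $(z_0,\mathfrak a)$ *summable* if, for every $f\in\mathcal M_p$, the classes of $\sigma^nf$ in $g\mathcal O_{z_0}/g\mathfrak a$ decay faster than exponentially in $n$. Their sum is the *Jackson sum* $J_pf$. Its coefficients are $r$-fold $q$-hypergeometric series and their derivatives.

### 1.4. New results

**Theorem A.** *Let $\mathcal D$ be any datum.*

*(a) For $\tau\notin\mathbb R$, the map $\Pi_p:M_p\to H^r(\mathcal C_p)$ is an isomorphism, and $\iota_\gamma^*\mathcal C_{\gamma p}=\mathcal C_p$. Hence, for generic $p$, the equation*
$$\iota_\gamma^*\Pi_{\gamma p}\mathbf f=\Omega_\gamma(p)\,\Pi_p\mathbf f$$
*defines matrices with $\Omega_{\gamma\gamma'}(p)=\Omega_\gamma(\gamma'p)\Omega_{\gamma'}(p)$.*

*(b) The matrices $\Omega_\gamma^{\pm1}$ are meromorphic for $\tau\notin\mathbb R$. For $c\neq0$ they extend meromorphically to $\mathbb C^m\times\mathbb C_\gamma$. They are holomorphic if the vectors $\mathbf f$ are $R$-bases modulo torsion. If $\nu=1$, then $\Omega_T=1$.*

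*(c) Summability is preserved by $(z,p)\mapsto(z/j_\gamma,\gamma p)$, and for generic $p$ every Jackson sum satisfies*
$$(J_{\gamma p}\mathbf f)(z/j_\gamma)=\Omega_\gamma(p)\,(J_p\mathbf f)(z).$$

For $s\in\mathbb R^r$ put
$$W(s)=\tfrac12s^\top As-\tfrac12\sum_i\min(Q_i\cdot s,0)^2 .$$
Call $\mathcal D$ *nondegenerate* if both of the following hold:

1. Some vector $k^*$ has $Q_i\cdot k^*<0$ for all $i$.
2. For each $s\ne0$, some vector $k$ has $k\cdot\nabla W(s)>0$, and $Q_i\cdot k<0$ whenever $Q_i\cdot s=0$.

No definiteness is required.

The *dual module* is $\mathcal M'=\bigcup_KR[x^{\pm1}]F_{-K}^{-1}$. It belongs to the datum with forms $-\ell_i$ and $\Theta'=\Theta^{-1}\prod\theta(\ell_i)^{-1}$. Since $W'=-W$, duality preserves nondegeneracy. When $\nu=1$, the identity $1/\phi(w;\tau)=\phi(w-\tau;-\tau)$ shows that $\mathcal M'$ is $\mathcal M$ with $q$ replaced by $q^{-1}$.

The *descendant state integrals* are
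$$Z(f,f')=\int_\Gamma f(z,p)\,f'(z/\tau,Sp)\,dz,\qquad f\in\mathcal M,\ f'\in\mathcal M'.$$
By (3) below, the integrand is a Gaussian times a product of Faddeev dilogarithms times a Laurent polynomial in $e(z_l)$ and $e(z_l/\tau)$. The contour $\Gamma$ is a bounded deformation of the usual one, specified in §4.3.

**Theorem B.** *Let $\mathcal D$ be nondegenerate and $\operatorname{Im}\tau>0$.*

*(a) The $R$-modules $M$ and $M'$ are finitely generated.*

*(b) (Self-duality.) There is an $R$-bilinear form $\beta:M\times M'\to R$ that is perfect on each $M_p\times M'_p$. Its matrix satisfies*
$$\Omega_\gamma(p)\,\beta(p)\,\Omega'_\gamma(p)^\top=j_\gamma^r\,\beta(\gamma p).$$

*(c) All descendant state integrals converge, and their matrix is $Z(p)=\tau^r\,\Omega_S(p)^{-1}\beta(Sp)$.*

*(d) Let $m=0$, and choose $\mathbf f,\mathbf f'$ to be $R$-bases modulo torsion. Then $\det\beta$ is a monomial, $\Omega_\gamma$ is holomorphic and invertible on $\mathbb C_\gamma$, and $Z$ extends to an invertible holomorphic matrix on $\mathbb C'$.*

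*(e) (Factorization.) If also $\nu=1$, there are integers $k_l$ and matrices $U,U'$ of Laurent series in $q$, convergent and invertible for $0<|q|<1$, such that*
$$Z(\tau)=U(q)\operatorname{diag}(\tau^{r+k_l})\,U'(\tilde q)^\top,\qquad U(q)U'(q)^\top=\beta(q),$$
$$\Omega_\gamma(\tau)=U(e(\gamma\tau))\operatorname{diag}(j_\gamma^{-k_l})\,U(q)^{-1}.$$

**Corollary C.** *Let $A\in\mathbb Q^{r\times r}$ be symmetric and positive definite, and let $B\in\mathbb Q^r$. The Nahm sum*
$$\sum_{k\in\mathbb Z_{\ge0}^r}\frac{q^{k^\top Ak/2+B\cdot k}}{(q;q)_{k_1}\cdots(q;q)_{k_r}}$$
*is an entry of a holomorphic vector $\mathbf h$ on the upper half-plane with $\mathbf h(\gamma\tau)=\Omega_\gamma(\tau)\mathbf h(\tau)$, where $\Omega$ is a cocycle that extends meromorphically to the cut planes $\mathbb C_\gamma$. The extension can be taken holomorphic if no matrix $A-\operatorname{diag}(\varepsilon)$, $\varepsilon\in\{0,1\}^r$, has a vanishing principal minor.*

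The knot of [AGL] corresponds to one nondegenerate datum with $r=1$ (§5.2).

**Scope.** For degenerate data I do not control the poles. Theorem A gives the analytic continuation expected in [GW], but I do not compare $\Pi$ with the filtration-preserving solutions used there. The series in B(e) come from an existence theorem; the explicit series are those of A(c). Topological invariance and asymptotics are not addressed.

**Method and credit.** The complex $\mathcal C_p$ can be computed along either generator of $\Lambda$, and in suitable coordinates both computations still make sense for $\tau>0$. Forms modulo $dz$ on $(\mathbb C/\Lambda)\times\mathbb R$ are borrowed from Mochizuki's work on doubly periodic monopoles [Mo], which is related to the Riemann–Hilbert correspondence of Kontsevich and Soibelman. The pairing in §4 is modelled on the twisted period relations of [CM].

## 2. Preliminaries

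### 2.1. Faddeev's function

For $\tau\in\mathbb C'$ let $b=\sqrt\tau$ with $\operatorname{Re}b>0$. Put $c_b=\mathrm i(b+b^{-1})/2$ and $G(w)=\Phi_b(\mathrm i(w+1)/b-c_b)$. We use three standard facts [AK, App. A].

- **(F1)** $G(w)=\phi(w;\tau)/\phi(w/\tau;-1/\tau)$ for $\tau\notin\mathbb R$.
- **(F2)** $G(w)G(\tau-1-w)=e(-w^2/2\tau+\text{affine in }w)$, with coefficients holomorphic on $\mathbb C'$.
- **(F3)** $G$ is holomorphic in $(w,\tau)$ for $\operatorname{Re}(w/b)<\operatorname{Re}b$, and $1/G$ is holomorphic for $\operatorname{Re}(w/b)>-\operatorname{Re}(1/b)$. On closed strips of finite width in these half-planes they are $O(e^{C|w|})$, locally uniformly in $\tau$.

For the bound in (F3), the defining integral bounds $\log\Phi_b(x)$ for $\operatorname{Re}x\le0$ on closed substrips of $|\operatorname{Im}x|<\operatorname{Im}c_b$. Then (F2) handles $\operatorname{Re}x\ge0$, and $G(w)=(1-e(w))G(w+\tau)$ handles the other strips.

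Put $\tilde F_K(z)=F_K(z/\tau,Sp)$. By (F1), the product in (F2) equals $\theta(w;\tau)/\theta(w/\tau;-1/\tau)$. Hence
$$\frac{F_K}{\tilde F_{K'}}=e\Big(\frac{z^\top Az}{2\tau}+\text{affine in }z\Big)\prod_iG(\ell_i+K\tau-K').\tag{3}$$
The right side is defined for all $\tau\in\mathbb C'$.

On a tube where $\operatorname{Re}(z/b)$ is bounded, $\operatorname{Im}(z^\top Az/\tau)=O(1+|z|)$. So (F3) gives the following, locally uniformly in $p$.

> **(F4)** On such a tube, (3) is holomorphic of exponential growth when $K'\gg K$. Its reciprocal is holomorphic of exponential growth when $K\gg K'$.

Cauchy's estimates give the same bounds for derivatives.

### 2.2. Finite rank

Sabbah proved that holonomic modules over the quantum torus are stable under monomial substitutions, tensor products over the Laurent polynomial ring, and the Mellin transform ([Sa, §§2.3–2.4]; see [GL, §4]). In particular their coinvariants, which are the restriction of the Mellin transform to a point, are finite-dimensional.

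Over $\operatorname{Frac}R$, the module $\mathcal M$ is a tensor product of monomial substitutions of one-variable modules. Each of these is generated by a function $\phi$ or $\theta^{\pm1}$ satisfying a first-order equation (1). So $M$ has finite rank.

Since $M$ is countably generated, it becomes free on $\mathbf f$ after inverting countably many nonzero elements of $R$. Thus the generic points include all $p$ with $\tau\notin\mathbb R$ outside a countable union of hypersurfaces.

### 2.3. A lemma on cylinders

Let $b$ be any number with $\lambda=2\pi\operatorname{Re}b>0$, and let $C\in\mathbb R\setminus\lambda\mathbb Z$. Let $\mathcal T_C$ consist of the smooth functions of $(a,y)\in(\mathbb R/\mathbb Z)^r\times\mathbb R^r$ all of whose derivatives are $O(e^{C\sum|y_l|})$. Put
$$X_l=e(a_l+\mathrm iby_l),\qquad L_l=\partial_{a_l}+\tfrac{\mathrm i}{b}\partial_{y_l},\qquad d_1=\sum_l da_l\,L_l .$$

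**Lemma 1.** *Consider the complex of forms in the $da_l$ with coefficients in $\mathcal T_C$ and differential $d_1$.*

*(i) If $C>0$, its cohomology lies in degree $0$ and is spanned by the $X^\mu$ with all $\lambda|\mu_l|<C$.*

*(ii) If $C<0$, it has no cohomology in degrees below $r$. A top form $h\,da$ is exact if $\int hX^\mu\,da\,dy=0$ whenever all $\lambda|\mu_l|<|C|$.*

*Primitives are given by linear operators. These preserve smoothness, uniform bounds and supports in auxiliary variables. They also preserve holomorphic dependence on parameters, including $b$ in a small disc.*

*Proof.* First let $r=1$. On the $n$-th Fourier coefficient in $a$, $L$ acts as $\frac{\mathrm i}b(\partial_y+2\pi nb)$. We invert it by
$$h_n\longmapsto \frac b{\mathrm i}\int_{y_0}^y e^{2\pi nb(y'-y)}h_n(y')\,dy',$$
with the following choices.

- If $\lambda|n|>|C|$, take $y_0=-\operatorname{sgn}(n)\infty$. This is a two-sided inverse. Its norm for the weight $e^{C|y|}$ is at most $|b|/(\lambda|n|-|C|)$.
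- If $\lambda|n|<C$, take $y_0=0$. This is a right inverse, and the kernel of $L$ on this mode is spanned by $X^n$.
- If $\lambda|n|<-C$, first subtract $\rho(y)e^{-2\pi nby}\int h_ne^{2\pi nby'}dy'$ from $h_n$, where $\rho$ is a bump function of integral $1$. Then take $y_0=-\infty$. This is a left inverse.

Fourier coefficients decay rapidly in $n$, and $\partial_y=\frac b{\mathrm i}(L-\partial_a)$ controls the $y$-derivatives. So these operators sum to an operator on $\mathcal T_C$. It is a homotopy from the identity to a finite-rank projector $\pi$. For $C>0$, $\pi$ lives in degree $0$ and has image $\ker L$. For $C<0$, it lives in degree $1$ and factors through the stated moments.

For general $r$, these operators act on separate pairs of variables, and the weight is a product. So the identity is homotopic to $\pi_1\cdots\pi_r$. The last assertions follow from the integral formulas. ∎

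## 3. Proof of Theorem A

### 3.1. The complex for arbitrary $\tau$

Fix $p_0\in\mathbb C^m\times\mathbb C$, allowing real $\tau$. Let $b$ be any holomorphic function of $p$ near $p_0$ with $\operatorname{Re}b>0$. On $\mathbb R^{3r}\ni(a,v,y)$ put
$$z=a+\tau v+\mathrm iby .\tag{4}$$
Modulo $dz$ we can eliminate $dy$. Forms are then written in $da$ and $dv$, and $d=d_1+d_2$ with
$$d_2=\sum_l dv_l\big(\partial_{v_l}+\tfrac{\mathrm i\tau}{b}\partial_{y_l}\big).$$
If $\tau\notin\mathbb R$, then (4) and $s=y\operatorname{Re}b/\operatorname{Im}\tau$ form a linear change of coordinates, and $v$ is the function of §1.3.

The relations among the $F_K$ and $\sigma^nF_K$ given by (1) have coefficients in $R[x^{\pm1}]$. So for all $\tau$ we may treat the $F_K$ as formal symbols subject to these relations. Integer translation of $a$ acts trivially on the symbols, and $v\mapsto v+n$ acts by $\sigma^n$.

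Let $V=(-2,2)^r$. Let $\widehat{\mathcal C}$ be the complex of germs at $p_0$ of invariant forms, holomorphic in $p$, that equal $F_Kh$ over $v\in V$. Here the coefficients of $h$ and all their $v$-derivatives are required to lie in one space $\mathcal T_C$, uniformly in $v$ and $p$. Invariance gives the same description over any bounded set of $v$. At a nearby $p$ with $\tau\notin\mathbb R$, such a form specializes to an element of $\mathcal C_p$.

**Proposition 2.** *The map $f\mapsto[\eta_f]$ is independent of $\rho$ and gives isomorphisms*
$$\mathcal O_{p_0}\otimes_RM\cong H^r(\widehat{\mathcal C}),\qquad M_p\cong H^r(\mathcal C_p).$$

*Proof.* The two proofs are identical, so we give the first. Choose $\rho_0\in C_c^\infty(V)$ with $\sum_n\rho_0(v+n)=1$.

Let $\eta$ be $d_1$-closed and of positive degree in $da$. Lemma 1(i) gives $\rho_0\eta=d_1(F_Kh')$, with $h'$ supported over $\operatorname{supp}\rho_0$. Summing translates gives $\eta=d_1\sum_n\sigma^n(F_Kh')$.

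Hence $\widehat{\mathcal C}$ has the same cohomology as its subcomplex of $d_1$-closed forms of degree $0$ in $da$. By Lemma 1(i) and $x_l=q^{v_l}X_l$, these are the invariant forms that are locally finite sums $\sum_\mu\omega_\mu(v,p)\,x^\mu F_K$. The differential acts on the $\omega_\mu$ as the exterior derivative in $v$.

On this subcomplex define $I(\eta)=\int_{\mathbb R^r}\rho_0\eta\in\mathcal O_{p_0}\otimes\mathcal M$ for $r$-forms $\eta$. Modulo the images of the $\sigma^n-1$, we have
$$I(\eta_f)=\sum_n\sigma^nf\int\rho_0(v)\rho(v+n)\,dv\equiv f,$$
$$I(d\psi)=-\sum_n\int\rho_0(v+n)\,d\rho_0(v)\wedge\psi\equiv-\sum_n\int\rho_0(v)\,d\rho_0(v-n)\wedge\psi=0 .$$

A compactly supported $r$-form on $\mathbb R^r$ with integral zero has a compactly supported primitive. The sum of its translates is therefore exact. This has three consequences. First, $[\eta_f]$ is independent of $\rho$. Second, by translating $\rho$, we get $[\eta_{\sigma^nf}]=[\eta_f]$. Third, applying it to $\rho_0\eta-I(\eta)\rho\,dv$ gives $[\eta]=[\eta_{I(\eta)}]$. So $I$ induces the inverse map. ∎

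### 3.2. Exchanging the two periods

Now let $\tau_0\in\mathbb C'$. Form $\widehat{\mathcal C}$ with $b=\sqrt\tau$. Let $\widehat{\mathcal C}^S$ be the complex for $S\mathcal D$ at $Sp$, formed with $1/b$. Identify the coordinates by
$$(\tilde a,\tilde v,\tilde y)=(v,-a,y).\tag{5}$$
Then $\tilde z=v+a/\tau+\mathrm iy/b=z/\tau$, so the two differentials agree.

For $\tau\notin\mathbb R$ we also have $\tilde s=|\tau|s$, because $\operatorname{Re}(1/b)=\operatorname{Re}b/|\tau|$ and $\operatorname{Im}(-1/\tau)=\operatorname{Im}\tau/|\tau|^2$. Thus (5) is $\iota_S$.

**Proposition 3.** *The rule $\tilde F_{K'}h\mapsto F_K\cdot(\tilde F_{K'}/F_K)h$, with the quotient defined by (3), is an isomorphism $\widehat{\mathcal C}^S\to\widehat{\mathcal C}$. For fixed $p$ with $\tau\notin\mathbb R$, the same rule gives $\iota_S^*\mathcal C_{Sp}=\mathcal C_p$.*

*Proof.* Compatibility with the relations among the symbols, and with integer translations of $a$ and $v$, amounts to functional equations for (3). These hold for $\tau\notin\mathbb R$, where the symbols are actual functions. They therefore hold on $\mathbb C'$. The rule commutes with $d$ because (3) is meromorphic in $z$.

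By invariance, both growth conditions can be tested with $a$ and $v$ bounded. There $\operatorname{Re}(z/b)$ is bounded. So (F4) shows that the rule is defined when $K\gg K'$ and preserves the growth condition. It shows the same for the inverse rule when $K'\gg K$. ∎

### 3.3. Parts (a) and (b)

The element $T$ changes neither $\Lambda$, nor $v$, nor the functions $F_K$. So $\iota_T^*\mathcal C_{Tp}=\mathcal C_p$. Since $\iota_{\gamma\gamma'}=\iota_\gamma\iota_{\gamma'}$, and $S,T$ generate the group, Propositions 2 and 3 prove (a).

The matrix $\Omega_T$ is a change of basis over $\operatorname{Frac}R$. It is invertible over $R$ when the $\mathbf f$ are bases modulo torsion. It is the identity when $\nu=1$.

For each $p_0\in\mathbb C^m\times\mathbb C'$, the two propositions give an isomorphism
$$\mathcal O_{p_0}\otimes M(S\mathcal D)\;\cong\;\mathcal O_{p_0}\otimes M(\mathcal D),\tag{6}$$
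where $R$ acts through $Sp$ on the left. In the bases $\mathbf f$, this is an invertible matrix of meromorphic germs. If the $\mathbf f$ are bases modulo torsion, divide (6) by torsion; the matrix and its inverse are then holomorphic.

Each row of the matrix records an identity between finitely many forms $\eta_f$ and an exact form, valid on a neighbourhood of $p_0$. Specializing shows that the matrix equals $\Omega_S(p)$ at a dense set of nearby points. So the local matrices glue. This proves (b) for $S$. The cocycle relation then gives meromorphy of every $\Omega_\gamma$ for $\tau\notin\mathbb R$.

The passage to general $\gamma$ follows [GW, Thm. 1.2]. If $c>0$, write $\gamma=T^kS\gamma'$, where $\gamma'$ has rows $(c,d)$ and $(c',d')$ with $0\le c'<c$. Then
$$j_{\gamma'}=(c'j_\gamma+1)/c,\qquad \gamma'\tau=j_\gamma/j_{\gamma'} .$$
So $\mathbb C_\gamma\subset\mathbb C_{\gamma'}$ and $\gamma'\mathbb C_\gamma\subset\mathbb C'$. If $c'=0$, then $\gamma'$ is a power of $T$. The cocycle relation and induction on $c$ now extend $\Omega_\gamma^{\pm1}$. For $c<0$ use $\Omega_\gamma(p)=\Omega_{\gamma^{-1}}(\gamma p)^{-1}$.

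### 3.4. Part (c)

For $\eta\in\mathcal C_p$, the form $\eta/g$ is smooth. Write it in $d\bar z$ and $ds$, and discard the terms containing some $d\bar z_l$. Replace each remaining coefficient $h$ by
$$\sum_\mu\partial_z^\mu h(z_0,s)\,(z-z_0)^\mu/\mu!\pmod{\mathfrak a},$$
and multiply by $g$. The result, $\operatorname{Tay}\eta$, is a form on $\mathbb R^r$ with values in $g\mathcal O_{z_0}/g\mathfrak a$. The map $\operatorname{Tay}$ commutes with $d$, with $\iota_\gamma^*$, and with multiplication by holomorphic germs.

For $z$ near $z_0$ and a lattice point $n=s+O(1)$, invariance gives
$$\eta(z,s)=F_K(z+n\tau)\,h(z+n\tau,s).\tag{7}$$
So summability implies that every $\operatorname{Tay}\eta$ decays faster than exponentially.

Conversely, $\int\rho(v+n)\,ds=1$ for every $z$. Hence the $n$-th term of $\operatorname{Tay}\eta_f$ has integral $(-1)^r\sigma^nf$. If $\rho$ has small support, these terms have disjoint supports, so decay of $\operatorname{Tay}\eta_f$ for all $f$ implies summability. Thus summability is a property of the complex $\mathcal C_p$, and it is preserved by $\gamma$.

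By Stokes' theorem, $(-1)^r\int\operatorname{Tay}\eta$ depends only on $[\eta]$. It sends $\Pi_pf$ to $J_pf$. Applying it to the definition of $\Omega_\gamma$ proves (c). ∎

## 4. Proof of Theorem B

Throughout this section $\mathcal D$ is nondegenerate and $\operatorname{Im}\tau>0$.

### 4.1. Finite generation

The argument follows Bieri and Strebel [BS]. The vectors in the definition of nondegeneracy can be taken integral. For $K\ge0$ we have $\sigma^{Kk^*}F_K\in R[x^{\pm1}]F_0$, so the $x^\mu F_0$ generate $M$.

Given $s\ne0$ and its vector $k$, put $g_i=Q_i\cdot k$ and
$$D=\prod_{g_i>0}(q^{-g_i}e(\ell_i);q)_{g_i},\qquad N=\frac{\sigma^k\Theta}{\Theta}\prod_{g_i<0}(q^{g_i}e(\ell_i);q)_{|g_i|}.$$
Then $\sigma^k(DF_0)=NF_0$. So $x^\mu(D-q^{k\cdot\mu}N)F_0=0$ in $M$ for every $\mu$.

Give $x^\mu$ the weight $s\cdot\mu$. Since $g_i>0$ forces $Q_i\cdot s\ne0$, the polynomial $D$ has a unique monomial of least weight. That weight is $\sum_{g_i>0}g_i\min(Q_i\cdot s,0)$, and the coefficient is a unit of $R$. All weights in $N$ are at least $s^\top Ak-\sum_{g_i<0}g_i\min(Q_i\cdot s,0)$. This exceeds the least weight in $D$ by $k\cdot\nabla W(s)>0$.

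Hence every $x^\mu F_0$ is an $R$-combination in $M$ of elements $x^{\mu+\delta}F_0$, where $\delta$ runs over a finite set, independent of $\mu$, with $s\cdot\delta>0$. By compactness, finitely many such sets serve all unit vectors $s$, with a uniform positive lower bound for $s\cdot\delta$.

Take $s=-\mu/\|\mu\|$, with the Euclidean norm. For large $\|\mu\|$ we get $\|\mu+\delta\|<\|\mu\|$. Induction on $\|\mu\|^2$ proves (a).

### 4.2. A modular pairing

**Lemma 4.** *Fix $K,K'$ and $c_0>0$. There are $k_0$ and $C$ with the following property. Suppose that for each $i$, either $Q_i\cdot n\le-k_0$ or $Q_i\cdot n'\ge k_0$. Then for $|\operatorname{Im}z|\le c_0\operatorname{Im}\tau$ the quotient below is holomorphic, and*
$$\left|\frac{F_K(z+n\tau)}{F_{K'}(z+n'\tau)}\right|\le|q|^{W(n)-W(n')-C(1+|n|+|n'|)} .\tag{8}$$
*The constants are locally uniform in $p$. If $m=0$ and $\nu=1$, they are uniform for $\operatorname{Im}\tau\ge1$, and $z$ may be replaced by $-z$ in the numerator.*

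*Proof.* Let $|\operatorname{Im}w|=O(\operatorname{Im}\tau)$ and $k_-=\min(k,0)$. All bounds below are up to a factor $|q|^{-C(1+|k|)}$.

The product formula bounds $\phi(w+k\tau)$ by $|q|^{-k_-^2/2}$. It also shows that $1/\phi(w+k\tau)$ is holomorphic and bounded for $k\gg0$. By (1),
$$\theta(w)/\phi(w+k\tau)=(-1)^ke(kw)\,q^{k(k-1)/2}\,\phi(-w+(1-k)\tau).$$
So this function is holomorphic and bounded by $|q|^{k_-^2/2}$. For $k\ll0$ its reciprocal is holomorphic and bounded by $|q|^{-k^2/2}$.

Therefore $\phi(w+k\tau)/\phi(w+k'\tau)$ is holomorphic and bounded by $|q|^{((k'_-)^2-k_-^2)/2}$ whenever $k\ll0$ or $k'\gg0$. Multiply over $i$ and use (2). For the last assertion use $\theta(-w)=-e(-w)\theta(w)$. ∎

Let $\xi:\mathbb R^r\to\mathbb R^r$ be smooth, and homogeneous of degree $0$ outside a compact set. Call it *$H$-admissible* if

- **(A1)** $\xi(s)\cdot\nabla W(s)\ge H|s|$ for large $|s|$;
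- **(A2)** $Q_i\cdot(s+\xi(s))\le-H$ whenever $Q_i\cdot s\le H$.

Both conditions are convex in $\xi$.

Such fields exist for every $H>0$. Indeed, the condition on $k$ in the definition of nondegeneracy is open in $s$ and convex in $k$. A partition of unity on the sphere gives $\varepsilon>0$ and a field $\xi_1$, homogeneous of degree $0$, with $\xi_1\cdot\nabla W\ge|s|$, and with $Q_i\cdot\xi_1\le-1$ where $|Q_i\cdot s|\le\varepsilon|s|$. Put
$$\xi=2H\big(\psi k^*+(1-\psi)\xi_1\big),$$
where $\psi$ is a cutoff equal to $1$ on a ball of radius $\varrho$. Then $Q_i\cdot\xi\le-2H$ where $|Q_i\cdot s|\le\varepsilon\varrho$, and $\xi$ is bounded independently of $\varrho$. So (A2) holds for large $\varrho$.

Let $\varphi_\xi(z,s)=(z,s+\xi(s))$, $\eta\in\mathcal C_p$ and $\eta'\in\mathcal C'_p$. Take $z$ bounded, $n=s+\xi(s)+O(1)$ and $n'=s+O(1)$. By (7), $\varphi_\xi^*\eta\wedge\eta'$ is a quotient as in (8) times a smooth form of exponential growth. The growth rate is independent of $\xi$.

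For large $H$, (A2) gives the hypothesis of Lemma 4. Since $\nabla W$ is Lipschitz and $\xi$ is bounded, (A1) gives
$$W(n)-W(n')\ge(H-C)|s|-O(1),$$
with $C$ independent of $\xi$. So for large $H$ the product is smooth. It decays, with its derivatives, at any prescribed exponential rate.

For closed $r$-forms we may therefore define
$$\langle\eta,\eta'\rangle_p=\int_{(\mathbb C/\Lambda)^r\times\mathbb R^r}\varphi_\xi^*\eta\wedge\eta'\wedge dz_1\cdots dz_r .$$
By Stokes' theorem this depends only on the cohomology classes. It is independent of $\xi$, by Stokes' theorem applied to the linear homotopy between two admissible fields.

The map $\iota_\gamma$ preserves orientation and carries $H$-admissible fields to $|j_\gamma|H$-admissible ones. Hence
$$\langle\iota_\gamma^*\eta,\iota_\gamma^*\eta'\rangle_p=j_\gamma^r\,\langle\eta,\eta'\rangle_{\gamma p}.\tag{9}$$
Set $\beta(f,f')=\langle\Pi_pf,\Pi_pf'\rangle_p$. Then (9) gives the matrix identity in (b).

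### 4.3. State integrals

With $b=\sqrt\tau$ and $s=y\operatorname{Re}b/\operatorname{Im}\tau$, define
$$\Gamma=\{\mathrm iby+\tau\xi(s):y\in\mathbb R^r\},$$
where $\xi$ is $H$-admissible and $H$ is large in terms of $f$, $f'$ and $p$. The undeformed contour $\mathrm ib\mathbb R^r$ is the real one in Faddeev's variable.

Put $\tilde f'(z)=f'(z/\tau,Sp)$, which is $\tau\mathbb Z^r$-periodic. Write a point near $\Gamma$ as $z=z_1+n\tau$, with $n=s+\xi(s)+O(1)$ and $\operatorname{Im}z_1$ bounded. For $n'=s+O(1)$, the point $z_1+n'\tau$ lies in a fixed tube around $\mathrm ib\mathbb R^r$.

By (F4), for some $K'$, the function $\tilde f'(z)=\tilde f'(z_1+n'\tau)$ is $F_{K'}(z_1+n'\tau)^{-1}$ times a holomorphic function of exponential growth. Lemma 4 now shows that $f\tilde f'$ is holomorphic and exponentially decaying near $\Gamma$. So $Z(f,f')$ converges, and it is unchanged by small translations of $\Gamma$.

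Take $\rho$ with small support, and put $\hat v=v-\xi(s)$. By (5), $\varphi_\xi^*\eta_f\wedge\iota_S^*\eta_{f'}$ is the sum of the $\Lambda^r$-translates of
$$\pm f\tilde f'\,\rho(\hat v)\rho(-a)\,d\hat v\wedge da .$$
Unfold the integral and use the coordinates $(a,\hat v,y)$. This gives
$$\langle\Pi_pf,\iota_S^*\Pi_{Sp}f'\rangle_p=\pm\iint\rho(\hat v)\rho(-a)\Big(\int_{\Gamma+a+\tau\hat v}f\tilde f'\,dz\Big)da\,d\hat v=\pm Z(f,f').$$
The sign depends only on $r$, and we choose the orientation that makes it $+$. Thus $Z=\beta(p)\Omega_S'(p)^\top=\tau^r\Omega_S(p)^{-1}\beta(Sp)$, which proves (c).

### 4.4. The form $\beta$ takes values in $R$

Unfolding the second factor gives
$$\beta(f,f')=\pm\sum_n\iint\rho(v-\xi(s)+n)\,\rho(v)\,\det\Big(\frac{\partial\xi}{\partial s}\Big)\,c_n(s+v)\,ds\,dv .\tag{10}$$
Here $c_n(w)$ is the mean of the rational function $(\sigma^nf)f'$ over the torus $|x_l|=|q|^{w_l}$. The sum is finite because $n=\xi(s)+O(1)$. The determinant has compact support by homogeneity.

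For a fixed $K$, the denominator of $(\sigma^nf)f'$ is a product of factors $1-q^ke(\ell_i)$ with $-K\le k<Q_i\cdot n+K$. On the torus, $|q^ke(\ell_i)|=|q|^{k+Q_i\cdot s+O(1)}$. For large $H$ there are three cases.

- If $|Q_i\cdot s|\le H/2$, then (A2) gives $Q_i\cdot n\le-H/2+O(1)$. There are no such factors.
- If $Q_i\cdot s>H/2$, all of them have $|q^ke(\ell_i)|<1$.
- If $Q_i\cdot s<-H/2$, then (A2) gives $k+Q_i\cdot s\le-H+O(1)$. All of them have $|q^ke(\ell_i)|>1$.

So each factor expands as a geometric series in a monomial $x^{\pm Q_i}$ with $\pm Q_i\cdot s>0$. These exponents lie in an open half-space, so only finitely many terms contribute to the constant term. Hence $c_n$ is an element of $R$ determined by $n$ and the signs of the $Q_i\cdot s$.

One field $\xi$ serves all $p$ in a small ball. There (10) is a finite linear combination of elements of $R$ with constant coefficients. By connectedness, $\beta(f,f')$ is a single element of $R$.

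### 4.5. Perfectness

Fix $p$, and suppose $\beta(f,f')=0$ for all $f'\in M'_p$. Let $\hat\eta=\varphi_\xi^*\eta_f$. The field $\xi$ and its derivatives are bounded, so the homotopy $\varphi_{t\xi}$, $0\le t\le1$, acts within $\mathcal C_p$. Thus $[\hat\eta]=\Pi_pf$. We show that $\hat\eta$ is exact.

Choose a large $C$, and then take $H$ large. By Lemma 4, as in §4.2, $\hat\eta=F_0h$ over $V$, with coefficients in $\mathcal T_{-C}$. Let $h_0$ be the coefficient of $da_1\cdots da_r$ in $h$. For the finitely many $\mu$ in Lemma 1(ii), and any $\rho$ of integral $1$ supported in $V$,
$$0=\beta(f,x^\mu/F_0)=\pm(\mathrm ib)^r\int\rho(v)\Big(\int h_0\,x^\mu\,da\,dy\Big)dv .$$
So these moments vanish for every $v\in V$. Lemma 1(ii) gives $\rho_0h_0\,da=d_1h'$. Subtracting $d\sum_n\sigma^n(F_0h')$ from $\hat\eta$ removes its component of degree $r$ in $da$.

Over $V$, the new form is some $F_K$ times a form with coefficients in $\mathcal T_{-C+C_0}$. The loss $C_0$ is independent of $C$, because putting the finitely many relevant translates over a common $F_K$ multiplies them by Laurent polynomials of bounded degree.

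The new form is closed, so its component of highest degree in $da$ is $d_1$-closed. Lemma 1(ii) removes that component in the same way, with the same loss. Choose $C>rC_0$ so that none of the weights used lies in $\lambda\mathbb Z$. After $r$ steps we reach a $d_1$-closed form of degree $0$ in $da$ and of negative weight. It vanishes by Lemma 1(ii).

So $\Pi_pf=0$, and $f=0$ by Proposition 2. Hence $M_p$ embeds in the dual of $M'_p$. The same argument for the dual datum gives $\dim M'_p\le\dim M_p$. Both dimensions are finite by (a), so $\beta$ is perfect. This completes (b).

### 4.6. Parts (d) and (e)

If $m=0$, then $R$ is a principal ideal domain. By (a), bases modulo torsion exist. By Theorem A(b), $\Omega_\gamma$ and $\Omega'_\gamma$ are then holomorphic and invertible. The identity in (b) continues to $\mathbb C_\gamma$.

Suppose that $\det\beta$ vanishes at some $\tau_0\in\mathbb C$. Take $\gamma=ST^k$ with $k\to+\infty$. Then one of the finitely many determinants in the orbit vanishes at infinitely many of the points $-1/(\tau_0+k)$, which accumulate at $0$. But these determinants are entire in $\tau$, and none is identically zero, by (b). So $\det\beta$ has no zeros and is a monomial. With (c), this proves (d).

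Now let $\nu=1$. Since $\Omega_T=1$, the involution $\Omega_{-I}$ is a holomorphic function of $q$ on the punctured unit disc. We claim that it is meromorphic at $q=0$.

The entries of $\Omega_{-I}\beta$ are pairings $\langle\iota_{-I}^*\eta_f,\eta_{f'}\rangle$. Write $z=\alpha+\tau\alpha'$ with $\alpha,\alpha'\in[0,1]^r$. At each point the integrand is a sum of boundedly many terms
$$f(-z+n\tau)\,f'(z+n'\tau),\qquad n=s+\xi(s)+O(1),\quad n'=s+O(1),$$
with bounded coefficients independent of $\tau$. By the uniform part of Lemma 4, one fixed $\xi$ bounds it by a constant times $|q|^{|s|-C}$ for all $\operatorname{Im}\tau\ge1$. So the pairings are $O(|q|^{-C})$, which proves the claim.

The cocycle $\Omega$ defines a holomorphic vector bundle on the modular orbifold. Let $L=\mathbb C\{q\}^{\operatorname{rank}M}$. By the claim, $L+\Omega_{-I}L$ is a lattice stable under $\Omega_{-I}$, so it extends the bundle over the cusp.

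Every holomorphic vector bundle on the compactified modular orbifold is a direct sum of line bundles of modular forms of integer weight. This theorem is due to Meier and Vistoli [Me]; see [CF] for the analytic setting. A splitting is a matrix $U$, holomorphic and invertible on the upper half-plane and meromorphic at the cusp, with
$$U(\gamma\tau)=\Omega_\gamma(\tau)\,U(\tau)\operatorname{diag}(j_\gamma^{k_l}).$$
In particular $U$ is a Laurent series in $q$. Put $U'^\top=U^{-1}\beta$. Then (c) gives (e). ∎

## 5. Applications

### 5.1. Proof of Corollary C

Choose $D\ge1$ with $D^2A$ integral. Split the Nahm sum according to $k=Dn+\varrho$, with $\varrho\in\{0,\dots,D-1\}^r$. For each $\varrho$ take a datum with $m=0$ and
$$\ell_i=Dz_i+(\varrho_i+1)\tau,\qquad \sigma^n\Theta=q^{D^2n^\top An/2+D(A\varrho+B)\cdot n}\,x^{D^2An}\,\Theta .$$

Let $z_0=0$ and let $\mathfrak a$ be the maximal ideal. For $f\in\mathcal M_p$, the class of $\sigma^nf$ vanishes when some $n_i$ is very negative. Otherwise it has Gaussian decay. So the pair is summable, locally uniformly in $\tau$, and the same holds throughout the orbit. Up to a power of $q$, the part of the Nahm sum indexed by $\varrho$ is
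$$(q;q)_\infty^{-r}\,(JF_0/\Theta)(0).$$

Let $\mathbf h$ list the functions $(q;q)_\infty^{-r}(J\mathbf f/\Theta)(0)$, taking one datum for each module in these orbits. By Theorem A(c), $\mathbf h$ transforms by $\Omega_\gamma$, twisted by the scalar cocycles of $\Theta$ and of $(q;q)_\infty$.

For $T$ these scalars are monomials in a root of $q$. For $S$ they are holomorphic and nowhere zero on $\mathbb C'$, by (F2) and the transformation law of Dedekind's eta function. So the induction of §3.3 extends the twisted cocycle to each $\mathbb C_\gamma$.

The Nahm sum equals $\mathbf c\cdot\mathbf h$, where $\mathbf c$ is rational in a root of $q$. The vector $(\mathbf c\cdot\mathbf h,\mathbf h)$ is obtained from $(0,\mathbf h)$ by a unipotent matrix, so it has the required property.

Finally, assume the condition on minors. Let $s\ne0$ have support $I$, and put $\varepsilon_l=1$ exactly when $s_l<0$. Then
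$$(\nabla W(s))_I=D^2\,(A-\operatorname{diag}\varepsilon)_{II}\,s_I\ne0 .$$
Take $k_I=(\nabla W(s))_I$, with small negative entries off $I$, and take $k^*=(-1,\dots,-1)$. So the data are nondegenerate, and Theorem B(d) applies. With its bases, $\mathbf c$ is a vector of Laurent polynomials, and the cocycle is holomorphic. ∎

### 5.2. The $(-2,3,7)$-pretzel knot

Take $r=\nu=1$, $m=0$, $(\ell_i)=(z+\tau,\,z+\tau,\,2z+\tau)$ and $\Theta=1/\theta(2z+\tau)$. Then $W(s)=2s^2$ for $s\ge0$ and $W(s)=-s^2$ for $s\le0$, so the datum is nondegenerate. In the variable $\mathrm iz/b+c_b$, the function $\Phi_b(0)^2F_0/\tilde F_0$ is the integrand of [AGL].

The relation
$$\sigma^{-1}F_0=(1-x)^2(1-x^{-2})(1-qx^{-2})\,F_0$$
gives the sixth-order recursion of [AGL] for $f_\lambda=(-x)^\lambda F_0$.

Let $|q|<1$. At $z_0=0$ the ideal $(z^3)$ is summable. With $\varepsilon=2\pi\mathrm iz$, and in the notation of [AGL],
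$$Jf_\lambda=\frac{(q;q)_\infty}{2\varepsilon}\Big(H^+_{\lambda,0}+H^+_{\lambda,1}\,\varepsilon+\tfrac12H^+_{\lambda,2}\,\varepsilon^2+O(\varepsilon^3)\Big).$$
The maximal ideals at $\tau/2$, $1/2$ and $(1+\tau)/2$ give $H^+_{\lambda,3}$, $H^+_{\lambda,4}$ and $H^+_{\lambda,5}$, up to factors independent of $\lambda$.

So the six series of [AGL] are Jackson sums of this datum, and the powers of $\tau$ in their automorphy factor come from $\varepsilon\mapsto\varepsilon/\tau$. Theorems A and B give the continuation of their cocycle for every $\gamma$.
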